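\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\sn}{\mathsf{S}}
\newcommand{\cs}{\mathsf{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Christoffel function on convex domains]{Order and uniform asymptotics of Christoffel function on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Christoffel function of an arbitrary convex body in $\R^d$ is computed at every point and for every degree $n$, up to a factor depending only on $d$. An inscribed ellipsoid and a circumscribed parallelotope both give the right order, as conjectured by Prymak. We also find the exact asymptotics, uniformly in the body and in the point. The relative error is $O((n\sqrt\delta)^{-1+\eps})$, where $\delta$ is an affine invariant distance to the boundary. The exponent $-1$ cannot be improved.
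\end{abstract}

\maketitle

\section{Introduction, results and remarks}

Let $\P_n$ be the space of polynomials of total degree at most $n$ in $d\ge2$ variables. The Christoffel function of a compact set $D\subset\R^d$ with non-empty interior and of a positive weight $w$ is
\[
\lambda_n(D,w,x)=\min\Bigl\{\int_D|P(u)|^2w(u)\,du:\ P\in\P_n,\ P(x)=1\Bigr\}.
\]
We omit $w$ when $w\equiv1$. There are two basic questions about this function on a convex body $D$.

The first is to find its \emph{behaviour}, that is, its order as a function of $n$ and $x$. Comparison with simple domains was used for this purpose by Kro\'o~\cite{Kr} and by Ditzian and Prymak~\cite{DiPr}. Prymak~\cite[Theorems~1.1 and~1.7]{Pr1} bounded $\lambda_n(D,x)$ from above in terms of the distance to the boundary and the size of one hyperplane section. These bounds are the best possible in terms of the data they use, but they need not give the order for a given body. In~\cite{Pr2} he proved that on planar convex bodies the best inscribed ellipse and the best circumscribed parallelogram both give the order, and he conjectured the same for every $d$. Dai and Prymak~\cite{DaPr} later constructed fast decreasing polynomials on all convex bodies. Their tools relate $\lambda_n$ to volumes of balls in Dubiner's metric, but do not address the conjecture.

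The second question is to find the \emph{asymptotics}. Berman, Boucksom and Witt Nystr\"om~\cite{BBW} proved that the normalized reciprocal of $\lambda_n$ converges weakly to the pluripotential equilibrium measure. For convex bodies the density of this measure was found by Burns, Levenberg, Ma'u and R\'ev\'esz~\cite{BLMR}. Pointwise limits were long known only for special domains, see~\cite{KrLu}. Recently Huang~\cite{Hu} obtained them for centrally symmetric convex bodies, uniformly on compact subsets of the interior. He also treats the off-diagonal kernel and more general measures, which we do not.

We answer both questions for all convex bodies. Below, $c$ and $C$ are positive constants that depend only on $d$ unless stated otherwise, and $A\approx A'$ means $cA\le A'\le CA$. We write $|E|$ for the volume of $E$, $B$ for the Euclidean unit ball, and $E^\circ=\{\eta:\eta\cdot u\le1\text{ for all }u\in E\}$ for the polar of $E$.

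Let $x$ be an interior point of a convex body $D$. We measure its distance to the boundary by
\[
\delta=\delta(D,x):=\max\{t:-t(D-x)\subset D-x\}\in(0,1].
\]
Clearly $\delta\ge\operatorname{dist}(x,\partial D)/\operatorname{diam}D$. Let $\M$ be the set of finitely supported probability measures on $(D-x)^\circ$ with barycentre at the origin. Define a norm and its dual ball by
\[
\|y\|^2:=\max_{\mu\in\M}\int(\eta\cdot y)^2\,d\mu(\eta),\qquad
K=K(D,x):=\{\xi:\xi\cdot y\le\|y\|\text{ for all }y\}.
\]
Following~\cite{Pr2}, with $T$ ranging over invertible affine maps, put
\begin{align*}
L(D,x)&:=\sup\bigl\{(1-|T^{-1}x|)^{1/2}|\det T|:\ x\in TB\subset D\bigr\},\\
U(D,x)&:=\inf\Bigl\{\prod_{j=1}^d(T^{-1}x)_j^{1/2}\,|\det T|:\ x\in T[0,\tfrac12]^d,\ D\subset T[0,1]^d\Bigr\}.
\end{align*}
Our first result confirms the conjecture of~\cite[Section~3]{Pr2}.

\begin{theorem}\label{order}
Let $D\subset\R^d$ be a convex body. At every interior point $x$,
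\begin{equation}\label{LU}
L(D,x)\approx U(D,x)\approx|K(D,x)|^{-1}.
\end{equation}
If $\delta(D,x)\ge\sigma n^{-2}$, $\sigma>0$, then, with constants depending on $d$ and $\sigma$,
\begin{equation}\label{inside}
\lambda_n(D,x)\approx n^{-d}|K(D,x)|^{-1}.
\end{equation}
If the centroid of $D$ is at the origin, then for all $x\in D$ and $n\ge1$
\begin{equation}\label{everywhere}
\lambda_n(D,x)\approx n^{-d}|K(D,x_n)|^{-1},\qquad x_n:=(1-2^{-3-d/2}n^{-2})x.
\end{equation}
\end{theorem}

The main result identifies the constant in~\eqref{inside}.

\begin{theorem}\label{asymp}
Let $\eps>0$. For every convex body $D\subset\R^d$, every interior point $x$ and every $n$ with $n\sqrt{\delta(D,x)}\ge1$,
\begin{equation}\label{main}
\left|\frac{n^d\,|K(D,x)|}{(2\pi)^d}\,\lambda_n(D,x)-1\right|\le\frac{C(d,\eps)}{\bigl(n\sqrt{\delta(D,x)}\bigr)^{1-\eps}}.
\end{equation}
\end{theorem}

No symmetry or smoothness is assumed, and the constant does not depend on $D$. One ingredient of the proof is an inequality between consecutive degrees, for which convexity is not needed.

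\begin{theorem}\label{degree}
If $D$ is star-like with respect to $x$, then for $n\ge1$
\[
\lambda_{n-1}(D,x)\le\Bigl(1+\frac dn\Bigr)^2\lambda_n(D,x).
\]
\end{theorem}

The last two theorems are sharp in the following sense.

\begin{theorem}\label{sharp}
{\rm(a)} If $D=-D$ and $x=0$, so that $\delta=1$, then the left-hand side of~\eqref{main} is at least $d/(3n)$ for infinitely many $n$.

{\rm(b)} At a vertex of a simplex, equality holds in Theorem~\ref{degree} for every $n$.
\end{theorem}

\begin{remark}
Thus the exponent in~\eqref{main} is optimal up to $\eps$. We do not know whether~\eqref{main} holds with $\eps=0$.
\end{remark}

\begin{remark}
Lemma~\ref{dual}(a) and formula~\eqref{ellipse} below show that $\|y\|\le1$ exactly when $D$ contains an ellipse of the form $x+y\sin t+a(1-\cos t)$. So $\|\cdot\|$ is the norm given by the inscribed ellipse method of Sarantopoulos. By~\cite{BLMR} it is the Baran metric, and $d!\,(2\pi)^{-d}|K(D,x)|$ is the density of the equilibrium probability measure. We do not use these facts. Our description by measures is an infinitesimal counterpart of Ma'u's description~\cite{Ma} of the extremal function by circumscribed simplices and strips.
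\end{remark}

\begin{remark}
Theorem~\ref{asymp} is an analogue of the local Weyl law of Avakumovi\'c, Levitan and H\"ormander for a metric that need not be smooth or Riemannian. Its proof uses wave packets, as in the second dyadic decomposition of Fefferman and of Seeger, Sogge and Stein, with Macbeath regions as frequency cells. The local comparison of polynomials with functions whose spectrum lies in $nK$ is also the idea behind~\cite{Hu}.
\end{remark}

Section~\ref{tools} collects the tools and Section~\ref{appl} gives applications. Theorems~\ref{order} and~\ref{asymp} are proved in Sections~\ref{proof1} and~\ref{proof2}, and Theorem~\ref{sharp} in Section~\ref{sharpness}.

\section{Tools and auxiliary results}\label{tools}

By the definition, $\lambda_n(D,x)$ increases with $D$. Under an affine map $T$, each of $\lambda_n$, $L$, $U$ and $|K|^{-1}$ is multiplied by $|\det T|$, while $\delta$ does not change. We need three known estimates.

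\begin{lemma}\label{known}
{\rm(a) (\cite[Theorem~6.3]{DiPr})} If $D\subset T[0,1]^d$ and $Ty\in D$, then
\[
\lambda_n(D,Ty)\le C|\det T|\prod_{j=1}^d\bigl(n^{-2}+n^{-1}\sqrt{y_j}\bigr).
\]

{\rm(b) (\cite[(2.3)]{Pr1})} If $|y|\le1-\sigma n^{-2}$, then $\lambda_n(B,y)\ge c(d,\sigma)n^{-d}\sqrt{1-|y|^2}$.

{\rm(c) (\cite[Proposition~1.4]{Pr1})} If $D$ is star-like with respect to the origin and $x\in D$, then $\lambda_n(D,x)\approx\lambda_n(D,x_n)$, with $x_n$ as in~\eqref{everywhere}.
\end{lemma}

Now let $x=0$ be an interior point of a convex body $D$. For $\mu\in\M$ put $\Sigma_\mu=\int\eta\eta^T\,d\mu$. These matrices form a compact convex set, a section of the convex hull of $\{(\eta,\eta\eta^T):\eta\in D^\circ\}$. By Carath\'eodory's theorem, each of them is attained by a measure with at most $C$ atoms. Fix such a measure $\mu_0$, with masses $p_j$ at points $\eta_j$, for which $\Sigma_0:=\Sigma_{\mu_0}$ has the largest determinant. This choice is borrowed from John's theorem on extremal ellipsoids.

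\begin{lemma}\label{dual}
{\rm(a)} Let $Q\ge0$ be a quadratic form with $\int Q\,d\mu\le1$ for all $\mu\in\M$. Then there is $s\in D$ such that $Q(\eta)\le1-\eta\cdot s$ on $D^\circ$.

{\rm(b)} If $\xi\in\partial K$, then $\xi=\Sigma_\mu y$ for some $\mu\in\M$ and $y$ with $\|y\|=y^T\Sigma_\mu y=1$.

{\rm(c)} We have $\sqrt\delta\,|\eta\cdot y|\le\|y\|$ for $\eta\in D^\circ$, $y\in\R^d$, and $\|u\|\le\delta^{-1/2}$ for $u\in D$.

{\rm(d)} The matrix $\Sigma_0$ is invertible, and $\operatorname{tr}(\Sigma_0^{-1}\Sigma_\mu)\le d$ for $\mu\in\M$. In particular, $y^T\Sigma_0y\le\|y\|^2\le d\,y^T\Sigma_0y$.

{\rm(e)} The numbers $l_j:=\max_{u\in D}(1-\eta_j\cdot u)$ satisfy $1\le l_j\le\min\{1/p_j,2/\delta\}$.
\end{lemma}

\begin{proof}
(a) The concave envelope of $Q$ on $D^\circ$ is at most $1$ at the origin, which is an interior point of $D^\circ$. Let $-s$ be a supergradient there. The inequality follows, and $Q\ge0$ gives $s\in D^{\circ\circ}=D$.

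(b) The set of $\xi$ with $\xi\xi^T\le\Sigma_\mu$ for some $\mu$ is compact and convex. It is the union of the ellipsoids $\Sigma_\mu^{1/2}B$, so its support function is $\|\cdot\|$ and it equals $K$. Given $\xi\in\partial K$, take such a $\mu$, and take $y$ with $\xi\cdot y=\|y\|=1$. The matrix $\Sigma_\mu-\xi\xi^T$ is positive semidefinite, and its form is non-positive at $y$. Hence it annihilates $y$.

(c) If $\eta\in D^\circ$, then $-\delta\eta\in D^\circ$. The centred measure on these two points has $\Sigma_\mu=\delta\eta\eta^T$, which gives the first inequality. For the second, integrate $(1-\eta\cdot u)(\delta^{-1}+\eta\cdot u)\ge0$ against $\mu$.

(d) An average of the matrices $\delta\eta\eta^T$ over a basis contained in $D^\circ$ is invertible, so $\det\Sigma_0>0$. Now differentiate $\log\det((1-t)\Sigma_0+t\Sigma_\mu)$ at $t=0$.

(e) For $u\in D$, the non-negative numbers $p_j(1-\eta_j\cdot u)$ add up to $1$, and $-\eta_j\cdot u\le1/\delta$.
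\end{proof}

\begin{proof}[Proof of Theorem~\ref{degree}]
Let $x=0$ and let $P=\sum_{j=0}^nP_j$ be the real extremal polynomial of degree $n$, split into homogeneous parts. Put $\tau_j=j+d/2$ and
\[
Q=\sum_{j=0}^nb_jP_j\in\P_{n-1},\qquad b_j=\frac{\tau_n-\tau_j}{\tau_n+\tau_j}.
\]
Since $1-b_ib_j=\frac{2\tau_n(\tau_i+\tau_j)}{(\tau_n+\tau_i)(\tau_n+\tau_j)}$, for every unit vector $\theta$ and $r>0$ we have
\[
\int_0^r(P^2-Q^2)(t\theta)\,t^{d-1}\,dt=2\tau_nr^d\Bigl(\sum_{j=0}^n\frac{P_j(r\theta)}{\tau_n+\tau_j}\Bigr)^2\ge0.
\]
Hence $\int_DQ^2\le\int_DP^2$. It remains to note that $Q(0)=n/(n+d)$.
\end{proof}

\section{Applications and examples}\label{appl}

We first pass to continuous weights. The comparison argument is that of Kro\'o and Lubinsky~\cite{KrLu}. Theorem~\ref{degree} supplies the stability in the degree that it requires.

\begin{corollary}
Let $w$ be positive and continuous on a convex body $D$. Then $\lambda_n(D,w,x)/\lambda_n(D,x)\to w(x)$ uniformly on $D$. In particular, at every interior point
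\[
\lim_{n\to\infty}n^d\lambda_n(D,w,x)=\frac{(2\pi)^dw(x)}{|K(D,x)|}.
\]
\end{corollary}

\begin{proof}
Let $j=\lfloor\sqrt n\rfloor$ and $q(u)=(1-|u-x|^2/(\operatorname{diam}D)^2)^j$. Uniformly in $x,u\in D$, we have $wq^2\le w(x)+o(1)$ and $w(x)q^2\le(1+o(1))w$. Multiplying extremal polynomials by $q$ gives
\[
(w(x)-o(1))\lambda_{n+2j}(D,x)\le\lambda_n(D,w,x)\le(w(x)+o(1))\lambda_{n-2j}(D,x).
\]
Apply Theorems~\ref{degree} and~\ref{asymp}.
\end{proof}

\begin{remark}
Theorem~\ref{degree} gives $\lambda_n(D,x)\le4^d\lambda_{2n}(D,x)$ at every point of a convex body. By the argument of Bos and Vianello, reproduced in~\cite[Section~4]{Pr2}, the nodes of a Tchakaloff formula of degree $4n$ then form a norming set for $\P_n$ with constant $2^d$. This is a short proof of the existence of optimal polynomial meshes, first established in~\cite{DaPr}.
\end{remark}

Next we consider the $l_\alpha$ balls. The planar case was conjectured in~\cite{Pr1} and settled in~\cite{PrUs}.

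\begin{proposition}
Let $1<\alpha\le2$, $f(u)=\sum_j|u_j|^\alpha$ and $D=\{f\le1\}\subset\R^d$. For $x\in D$ put $\Delta_n=1-f(x)+n^{-2}$. With constants depending on $d$ and $\alpha$,
\[
\lambda_n(D,x)\approx n^{-d}\sqrt{\Delta_n}\,\prod_{j=1}^d(|x_j|^\alpha+\Delta_n)^{\frac1\alpha-\frac12}.
\]
\end{proposition}

\begin{proof}
For an interior point $x$ put $\Delta=1-f(x)$, $a_j=(|x_j|^\alpha+\Delta)^{1/\alpha-1/2}$ and $\Pi=\sqrt\Delta\prod a_j$. By Theorem~\ref{order} it suffices to show that $L\ge c\Pi$ and $U\le C\Pi$. This is clear if $\Delta\ge1/2$. So let $\Delta<1/2$ and $x_1\ge x_j\ge0$ for all $j$; then $a_1\approx\partial_1f(x)\approx1$.

The first order Taylor remainder of $|t|^\alpha$ with increment $s$ is at most
\begin{equation}\label{taylor}
C\min\{|s|^\alpha,s^2|t|^{\alpha-2}\}\le\tfrac{\Delta}{2d}+Cs^2(|t|^\alpha+\Delta)^{1-2/\alpha}.
\end{equation}
Hence $D$ contains the ellipsoid $TB=\{x+u:\nabla f(x)\cdot u+C\sum u_j^2/a_j^2\le\Delta/2\}$. Completing the squares, we see that its semi-axes are $\approx a_j$ and $1-|T^{-1}x|\approx\Delta$. So $L\ge c\Pi$.

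Let $z_1=x$ and $z_j=x+\sqrt\Delta\,a_je_j$ for $j\ge2$. The affine functions $\ell_j(u)=1-f(z_j)-\nabla f(z_j)\cdot(u-z_j)$ satisfy $0\le\ell_j\le C$ on $D$, and $\ell_j(x)\le C\Delta$ by~\eqref{taylor}. For $j\ge2$, the vector $\nabla\ell_j-\nabla\ell_1$ is a multiple of $e_j$ of length at least $c\sqrt\Delta/a_j$. So the parallelotope $\{0\le\ell_j\le2C\}$ gives $U\le C\Pi$.
\end{proof}

\section{Proof of the two-sided estimate}\label{proof1}

\begin{proof}[Proof of Theorem~\ref{order}]
Let $x=0$. After a linear map we may assume that $\Sigma_0$ is the identity matrix $\mathrm{Id}$. Then $B\subset K\subset\sqrt d\,B$ by Lemma~\ref{dual}(d).

By Lemma~\ref{dual}(a),(d), there is $s\in D$ with $|\eta|^2/d\le1-\eta\cdot s$ on $D^\circ$. Let $Ty=s/2+Ay$, where $A=(\mathrm{Id}/d+ss^T/4)^{1/2}$. For $\eta\in D^\circ$,
\[
\max_{u\in TB}\eta\cdot u=\frac{\eta\cdot s}2+\Bigl(\frac{|\eta|^2}d+\frac{(\eta\cdot s)^2}4\Bigr)^{1/2}\le\frac{\eta\cdot s}2+\Bigl|1-\frac{\eta\cdot s}2\Bigr|=1,
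\]
so $TB\subset D$. Moreover,
\[
1-|T^{-1}0|^2=(1+d|s|^2/4)^{-1},\qquad\det A=d^{-d/2}(1+d|s|^2/4)^{1/2}.
\]
Thus $L\ge c$. Since $|s|^2\le\|s\|^2\le1/\delta$, we also have $1-|T^{-1}0|\ge c\delta$. Lemma~\ref{known}(b) now gives the lower bound in~\eqref{inside}.

Next, $\sum p_j\eta_j\eta_j^T=\mathrm{Id}$ and the sum has at most $C$ terms. By the Cauchy--Binet formula we can number them so that $p_1\cdots p_d\det(\eta_1,\dots,\eta_d)^2\ge c$. Define another affine map $T$ by $(T^{-1}u)_j=(1-\eta_j\cdot u)/(2l_j)$, $j\le d$. Then $D\subset T[0,\frac12]^d$, and by Lemma~\ref{dual}(e)
\[
\prod_{j=1}^d(T^{-1}0)_j^{1/2}\,|\det T|=\frac{\prod_{j\le d}(2l_j)^{1/2}}{|\det(\eta_1,\dots,\eta_d)|}\le C,\qquad(T^{-1}0)_j\ge\frac\delta4.
\]
Thus $U\le C$, and Lemma~\ref{known}(a) gives the upper bound in~\eqref{inside}.

Applying Lemma~\ref{known}(a),(b) to any fixed competitors in $U$ and $L$ and letting $n\to\infty$, we get $L\le CU$. This proves~\eqref{LU}.

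Finally, let the centroid be at the origin, so that $-D\subset dD$. With $t=2^{-3-d/2}n^{-2}$ we have $tD\subset D-x_n$ and $-(D-x_n)\subset(d+1)D$. Hence $\delta(D,x_n)\ge t/(d+1)$, and~\eqref{everywhere} follows from~\eqref{inside} and Lemma~\ref{known}(c).
\end{proof}

\section{Proof of the asymptotic formula}\label{proof2}

We split evaluation at $x$ into wave packets. A packet with frequencies inside $nK$ will be close to a polynomial of degree $n$, and one with frequencies outside will be nearly orthogonal to $\P_n$. To come close to the boundary of $nK$, we bend the packets along inscribed ellipses and refine them scale by scale. The last thin layer is handled by Theorem~\ref{degree}.

\subsection{Normalization}
Let $x=0$, $h=\sqrt\delta$ and $N=nh$. After a linear map, $\Sigma_0=\delta\,\mathrm{Id}$. Put $Y=\{y:\|y\|\le h\}$ and $H(\xi)=\max_{y\in Y}\xi\cdot y$. Then $nK=\{H\le N\}$, and by Lemma~\ref{dual}
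\[
d^{-1/2}B\subset Y\subset B,\qquad D^\circ\subset\sqrt d\,B,\qquad d^{-1/2}B\subset D\subset\delta^{-1}B.
\]
Let $k_n\in\P_n$ be the real polynomial with $\int_Dk_nP=P(0)$ for all $P\in\P_n$. By~\eqref{inside},
\[
k_n(0)=\int_Dk_n^2=\lambda_n(D,0)^{-1}\approx N^d.
\]
Fix an integer $I\ge6$ with $(5+d)/I\le\eps$, and put $R=N^{1/I}$. It suffices to prove, for $N$ larger than a constant depending on $d$ and $I$, that
\begin{equation}\label{goal}
\bigl|k_n(0)-(2\pi)^{-d}|nK|\bigr|\le CR^{5+d}N^{d-1}.
\end{equation}

We call a quantity \emph{negligible} if it is $O(N^{-k})$, where $k$ can be prescribed in advance. Constant factors may now depend on $d$, $I$, $k$ and on the order of the derivative being estimated. Exponents in bounds of the form $N^C$ depend only on $d$. We will add at most $N^C$ negligible terms, so in the end $k$ depends only on $d$. Note that $N^CR^{-r}$ is negligible for large $r$.

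Put $\vartheta=1-N^{-2}$. If $u\in\vartheta D$, then $u+N^{-2}D\subset D$, so $\lambda_n(D,u)\ge N^{-2d}\lambda_n(D,0)$. Consequently,
\begin{equation}\label{sup}
|k_{n'}|\le CN^{2d}\quad\text{on }\vartheta D,\qquad n'\le n.
\end{equation}

\subsection{Ellipses and phases}
Write $\sn=h^{-1}\sin(ht/2)$ and $\cs=\cos(ht/2)$, so that $\cs^2+\delta\sn^2=1$. For $y\in Y$, Lemma~\ref{dual}(a) gives $s\in\delta D\subset B$ such that
\begin{equation}\label{slack}
\sigma(\eta):=\delta-\eta\cdot s-(\eta\cdot y)^2\ge0,\qquad\eta\in D^\circ.
\end{equation}
The ellipse $\gamma(t)=2\sn\cs\,y+\sn^2s$ has $\gamma(0)=0$ and $\gamma'(0)=y$. It lies in $D$, because
\begin{equation}\label{ellipse}
1-\eta\cdot\gamma(t)=(\cs-\sn\,\eta\cdot y)^2+\sn^2\sigma(\eta).
\end{equation}

\begin{lemma}\label{poly}
{\rm(a)} If $P\in\P_r$ and $|P|\le1$ on $D$, then $|P(z)|\le e^{Crh|\Im z|}$ for $z\in\C^d$, $|z|\le c$.

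{\rm(b)} There is a polynomial $q$ of degree at most $C/h$ such that $|q(u)|\le C(1+|u|)^{-d-2}$ on $D$ and $|q(z)|\ge1/2$ for $z\in\C^d$, $|z|\le c$.
\end{lemma}

\begin{proof}
(a) Let $\gamma_j$ be the ellipse with $y=d^{-1/2}e_j$. The map $(t_1,\dots,t_d)\mapsto\frac1d\sum\gamma_j(t_j)$ sends $\R^d$ into $D$. It is uniformly bounded on the complex unit ball, and its differential at $0$ is $d^{-3/2}\mathrm{Id}$. So each $z$ with $|z|\le c$ is the image of a point with $|\Im t_j|\le C|\Im z|$. The composition of $P$ with this map is a trigonometric polynomial of degree at most $r$ in each $ht_j$, bounded by $1$ on $\R^d$. The claim follows.

(b) For an atom $\eta_j$ of $\mu_0$ and $u\in D$, write $1-\eta_j\cdot u=l_j\sin^2(\theta/2)$ with $\theta\in[0,\pi]$. Let $\theta_0$ correspond to $u=0$, and let $r=\lceil1/h\rceil$. Then
\[
q_j(u)=\frac{1+2\sum_{i=1}^r\cos i\theta\cos i\theta_0}{1+2\sum_{i=1}^r\cos^2i\theta_0}
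\]
belongs to $\P_r$, and $q_j(0)=1$. The usual bound for the Dirichlet kernel gives $|q_j|\le C(1+r|\theta-\theta_0|)^{-1}$. Also $|\eta_j\cdot u|\le\sqrt{l_j}\,|\theta-\theta_0|+l_j|\theta-\theta_0|^2/4$, so by Lemma~\ref{dual}(e)
\[
h^{-1}\sqrt{p_j}\,|\eta_j\cdot u|\le(1+r|\theta-\theta_0|)^2.
\]
The squares of the left-hand sides add up to $|u|^2$. Hence $q=\prod_jq_j^{2d+4}$ has the required decay. The lower bound follows from $q(0)=1$, part (a) and Cauchy's estimates.
\end{proof}

Let $\xi\ne0$. Apply Lemma~\ref{dual}(b) to $h\xi/H(\xi)\in\partial K$, and put $\nu=\mu/\delta$, $\omega(\eta)=h\,\eta\cdot y$. Then
\begin{equation}\label{nu}
\int\omega\eta\,d\nu=\frac\xi{H(\xi)},\quad\int\omega^2d\nu=1,\quad\int\omega\,d\nu=0,\quad\int|\eta|^2d\nu\le d,\quad|\omega|\le\sqrt d.
\end{equation}
For $z\in\C^d$ with $|z|\le c$, define the \emph{phase}
\[
\phi_\xi(z)=H(\xi)\,\frac2h\arcsin(hg(z)),\qquad g(z)=\int\omega\bigl(1-\sqrt{1-\eta\cdot z}\bigr)\,d\nu,
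\]
and put $\phi_0=0$. By~\eqref{nu}, $|g(z)|\le C|z|$. So $\phi_\xi$ is holomorphic, real on $\R^d$, and satisfies $|\phi_\xi(z)|\le CH(\xi)|z|$ and $\nabla\phi_\xi(0)=\xi$.

The next lemma is a version of the formulas of Lundin and Baran for the extremal functions of the ball and the simplex, cf.~\cite{Ma}.

\begin{lemma}\label{green}
The function $V(z)=\operatorname{arccosh}\sup_{\mu\in\M}\int|1-\eta\cdot z|\,d\mu$ is plurisubharmonic on $\C^d$, and $V(z)\le\log(1+|z|)+C$. Moreover, $|\Im\phi_\xi|\le H(\xi)V/h$ for $|z|\le c$, and $nV\le C$ within distance $cN^{-2}$ of $\vartheta D$.
\end{lemma}

\begin{proof}
Fix $\mu$, and let $Z$ be the vector with entries $(\mu\{\eta\}(1-\eta\cdot z))^{1/2}$ indexed by the atoms of $\mu$. Since $Z\cdot Z=1$, the real and imaginary parts of $Z$ are orthogonal and have lengths $\cosh\tau$ and $\sinh\tau$, where $\cosh2\tau=\int|1-\eta\cdot z|\,d\mu$. As $v$ runs over the real unit ball, $v\cdot Z$ fills the ellipse with these semi-axes and foci $\pm1$. Hence
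\[
\tau=\max_v|\Im\arcsin(v\cdot Z)|.
\]
Here $|\Im\arcsin|$ is the Green function of $\C\setminus[-1,1]$, which is subharmonic on $\C$. So $\tau$ is plurisubharmonic off finitely many hyperplanes, and hence everywhere by continuity. As $V=\sup_\mu2\tau$ is continuous, it is plurisubharmonic too. The growth bound is clear. By~\eqref{nu}, $hg=v\cdot Z$ for a unit vector $v$, which gives the bound on $\Im\phi_\xi$.

Finally, within distance $cN^{-2}$ of $\vartheta D$ we have $\Re(1-\eta\cdot z)\ge N^{-2}/2$ for all $\eta\in D^\circ$. Therefore
\[
\int|1-\eta\cdot z|\,d\mu\le1+N^2\int(\eta\cdot\Im z)^2d\mu\le1+C\delta N^{-2},
\]
and $V\le Ch/N=C/n$.
\end{proof}

\subsection{Cells and charts}
For $\xi\in\R^d$ and $m>0$, put
\[
\rho_{\xi,m}(y)=m+H(\xi)-\xi\cdot y,\qquad|\zeta|_{\xi,m}=\max_{y\in Y}\frac{|\zeta\cdot y|}{\rho_{\xi,m}(y)},
\]
and let $M(\xi,m)=\{\zeta:|\zeta-\xi|_{\xi,m}\le1/4\}$. For $\zeta\in M(\xi,m)$ and $y\in Y$ we have $\zeta\cdot y\le\xi\cdot y+\rho_{\xi,m}(y)/4\le H(\xi)+m/4$. If $\xi\cdot y=H(\xi)$, then also $\zeta\cdot y\ge H(\xi)-m/4$. Hence
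\begin{equation}\label{slow}
|H(\zeta)-H(\xi)|\le\tfrac m4,\qquad\tfrac12\rho_{\xi,m}\le\rho_{\zeta,m}\le\tfrac32\rho_{\xi,m}\ \text{ on }Y,\qquad\zeta\in M(\xi,m).
\end{equation}
We call $M=M(\xi,m)$ a \emph{cell} with centre $\xi$ and level $m$ if $H(\xi)\le RN/2$ and $m\in\{R^5,R^6,\dots,R^{I+1}\}$. On a cell, $H\le N^2$. Also $c\le|M|\le N^C$.

\begin{lemma}\label{chart}
For every cell $M(\xi,m)$ there are vectors $y,v_2,\dots,v_d$ with $y\pm v_j\in Y$ and $\rho_{\xi,m}(y\pm v_j)\le2m$, and an entire map $\Gamma:\C^d\to\C^d$ of the variable $w=(t,\beta)=(t,\beta_2,\dots,\beta_d)$, real on $\R^d$, with the following properties. Here $\Omega=\{w\in\C^d:|w|<c_0\}$, and $c_0>0$ depends only on $d$.

{\rm(a)} $|\Gamma(w)|\le C|w|$ on $\Omega$. The matrix $\Lambda=d\Gamma(0)$ has columns $\vartheta y,\vartheta v_2,\dots,\vartheta v_d$, and $|\Lambda^T\zeta|\approx m|\zeta|_{\xi,m}$ for all $\zeta\in\R^d$.

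{\rm(b)} For real $\beta$ with $|\beta|<c_0$, the map $t\mapsto\Gamma(t,\beta)$ is a trigonometric polynomial of degree at most one in $ht$, and it sends $\R$ into $\vartheta D$.

{\rm(c)} If $H(\zeta)\le N^2$ and $w\in\Omega$, then
\begin{equation}\label{key}
|\phi_\zeta(\Gamma(w))-\zeta\cdot\Lambda w|\le C\rho_{\zeta,m}(y)|w|^2.
\end{equation}
\end{lemma}

\begin{proof}
Consider the cap $Y_0=\{y'\in Y:\rho_{\xi,m}(y')\le2m\}$, and choose $y_1,\dots,y_d\in Y_0$ with the largest $|\det(y_1,\dots,y_d)|$. By Cramer's rule, every point of $Y_0$ is a combination of the $y_i$ with coefficients in $[-1,1]$. Let $y^*\in Y$ satisfy $\xi\cdot y^*=H(\xi)$. For any $y'\in Y$, both $y^*$ and $y^*+m(y'-y^*)/\rho_{\xi,m}(y')$ lie in $Y_0$. It follows that $m|\zeta|_{\xi,m}\approx\max_i|\zeta\cdot y_i|$. Put $y=\frac1d\sum y_i$ and $v_j=(y_j-y_1)/d$. Then $y\pm v_j\in Y_0$, and the equivalence in (a) holds.

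Let $s_j^\pm$ and $\sigma_j^\pm$ correspond to $y\pm v_j$ as in~\eqref{slack}. Let $s$ be the mean of all the vectors $s_j^\pm$, and put $s_j=(s_j^+-s_j^-)/4$. Then $\sigma=\delta-\eta\cdot s-(\eta\cdot y)^2$ is the mean of the functions $\sigma_j^\pm+(\eta\cdot v_j)^2$. Therefore, on $D^\circ$,
\[
0\le\sigma\le C,\qquad(\eta\cdot v_j)^2\le C\sigma,\qquad|\eta\cdot s_j+(\eta\cdot y)(\eta\cdot v_j)|\le C\sigma.
\]
Define $\Gamma=\vartheta\Gamma_0$, where
\[
\Gamma_0(t,\beta)=2\sn\cs\,y+\sn^2s+\sum_{j=2}^d\beta_j(\cs^2v_j+\sn\cs\,s_j).
\]
This gives (a). Put $v=\sum\beta_jv_j$ and $X=\cs-\sn\,\eta\cdot y-\frac12\cs\,\eta\cdot v$. By~\eqref{ellipse} and the last three inequalities, for all complex $t$ and $\beta$
\begin{equation}\label{square}
1-\eta\cdot\Gamma_0=X^2+\sigma\bigl(\sn^2+O(|\beta||\sn\cs|+|\beta|^2|\cs|^2)\bigr).
\end{equation}
Let $t$ and $\beta$ be real, with $\beta$ small. If $4\sqrt d\,|\sn|\ge|\cs|$, the expression multiplying $\sigma$ is non-negative. Otherwise $X^2\ge\cs^2/4$, while the second term is at least $-C|\beta|\cs^2$. In both cases $\eta\cdot\Gamma_0\le1$, which proves (b).

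Now let $w$ be complex and small, let $\zeta\ne0$, and put $\hat\zeta=\zeta/H(\zeta)$. By~\eqref{square}, $\sqrt{1-\eta\cdot\Gamma_0}=X+O(\sigma)$. Using~\eqref{nu} with the data $\nu,\omega,g$ of $\zeta$, we get
\[
g\circ\Gamma_0=\sn\,\hat\zeta\cdot y+\tfrac12\cs\,\hat\zeta\cdot v+O\Bigl(\int\sigma\,d\nu\Bigr).
\]
By the Cauchy--Schwarz inequality,
\[
\int\sigma\,d\nu=1-\int(\eta\cdot y)^2d\nu\le1-(\hat\zeta\cdot y)^2\le2(1-\hat\zeta\cdot y).
\]
Also $|\hat\zeta\cdot v_j|\le1-\hat\zeta\cdot y$, because $y\pm v_j\in Y$. Thus $g\circ\Gamma_0=\sn+O(1-\hat\zeta\cdot y)$, and so $\phi_\zeta\circ\Gamma_0=H(\zeta)t+O(H(\zeta)-\zeta\cdot y)$. Replacing $\Gamma_0$ by $\Gamma$ adds an error $O(H(\zeta)N^{-2})=O(1)$. So the holomorphic function $\phi_\zeta\circ\Gamma-H(\zeta)t$ is $O(\rho_{\zeta,m}(y))$ on a fixed ball. Subtracting its linear part and applying Cauchy's estimates gives~\eqref{key}.
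\end{proof}

We fix one such \emph{chart} $\Gamma$ for each cell $M$. For $\zeta\in M$, the right-hand side of~\eqref{key} is at most $Cm|w|^2$ by~\eqref{slow}. This lets us invert $\Gamma$. Choose $\zeta_j$ with $\Lambda^T\zeta_j=c_1me_j$, where $c_1$ is so small that $\xi+\zeta_j\in M$. Put
\[
F=(F_1,\dots,F_d),\qquad F_j=\frac{\phi_{\xi+\zeta_j}-\phi_\xi}{c_1m}.
\]
Then $F(\Gamma(w))=w+O(|w|^2)$. Let $G(w)=w+O(|w|^2)$ be the inverse of $F\circ\Gamma$ on a fixed ball. After decreasing $c_0$, the map $\Gamma$ is biholomorphic on $\Omega$, with inverse $G\circ F$. The differential of this inverse is at most $N^C$.

The function $\det d\Gamma$ is bounded and has no zeros in $\Omega$. By Lemma~\ref{chart}(a), $|\det\Lambda|\ge N^{-C}$. Harnack's inequality for $\log(C/|\det d\Gamma|)$ shows that $J(w):=\det\Lambda/\det d\Gamma(w)$ satisfies $|\log|J(w)||\le C|w|\log N$ for $|w|\le c_0/2$. In particular, $|J|\approx1$ for $|w|\le2m^{-1/2}$.

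\subsection{Wave packets}
An \emph{amplitude} for a cell $M=M(\xi,m)$ is a smooth complex-valued function supported in $M$ whose derivatives of every order, measured in the norm $|\cdot|_{\xi,m}$, are $O(1)$. Put $\check a(z)=(2\pi)^{-d}\int a(\zeta)e^{i\zeta\cdot z}\,d\zeta$. For an amplitude $a$, integration by parts gives, for every $r$ and all $w\in\C^d$,
\begin{equation}\label{decay}
|\check a(\Lambda w)|\le C|M|(1+m|w|)^{-r}\max_{\zeta\in M}|e^{i\zeta\cdot\Lambda w}|.
\end{equation}
Fix $\chi\in C^\infty(\C^d)$, $0\le\chi\le1$, supported in the unit ball and equal to $1$ for $|w|\le1/2$. For any smooth $a$ supported in $M$, define the \emph{packet} $e=e_M[a]$ by
\[
e(\Gamma(w))=\check a(\Lambda w)J(w)\chi(m^{1/2}w),\qquad w\in\Omega,
\]
and by $e=0$ outside $\Gamma(\Omega)$. Real points of $\Gamma(\Omega)$ come from real $w$, since $\Gamma$ is injective and commutes with conjugation. Thus
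\begin{equation}\label{pair}
e(0)=(2\pi)^{-d}\int a,\qquad\int_Dfe=|\det\Lambda|\int_{\R^d}f(\Gamma(w))\check a(\Lambda w)\chi(m^{1/2}w)\,dw.
\end{equation}
As $|M|\approx m^d/|\det\Lambda|$, the packet of an amplitude satisfies $\int_D|e|^2\le C|M|$.

\begin{lemma}\label{inout}
Let $a$ be an amplitude for $M=M(\xi,m)$, and let $e=e_M[a]$.

{\rm(a)} If $n'\le n$ and $H(\xi)\ge n'h+3m$, then $\int_Dk_{n'}e$ is negligible.

{\rm(b)} If $H(\xi)\le N-3m$, then $\int_Dk_ne-e(0)$ is negligible.
\end{lemma}

\begin{proof}
(a) Let $\beta$ be real with $|\beta|<c_0$. By Lemma~\ref{chart}(b) and~\eqref{sup}, the function $t\mapsto k_{n'}(\Gamma(t,\beta))$ has frequencies in $[-n'h,n'h]$ and is bounded by $CN^{2d}$ on $\R$. The frequencies of $t\mapsto\check a(\Lambda w)$ are the numbers $\vartheta\,\zeta\cdot y$ with $\zeta\in M$. By~\eqref{slow} they are at least $H(\xi)-\frac94m-1>n'h$. So the integral over $t\in\R$ of the product of these two functions vanishes. Integrate over $\beta$ and compare with~\eqref{pair}. By~\eqref{decay}, inserting the cutoff causes a negligible error.

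(b) Put $n_1=(H(\xi)+m/4)/h\le n$ and $\psi(z)=n_1V(\vartheta z)$. Let $f=e/q\in C_c^\infty(\C^d)$, with $q$ from Lemma~\ref{poly}. At a point $z=\Gamma(w)$ with $|w|\le m^{-1/2}$, inequality~\eqref{key} and Lemma~\ref{green} give, for $\zeta\in M$,
\[
|\Im\zeta\cdot\Lambda w|\le|\Im\phi_\zeta(z)|+C\le|\Im\phi_\zeta(\vartheta z)|+C\le\psi(z)+C.
\]
The form $\bar\partial f$ is supported where $\frac12\le m^{1/2}|w|\le1$. So $e^{-\psi}|\bar\partial f|$ is uniformly negligible by~\eqref{decay}. Since $\psi$ is plurisubharmonic, H\"ormander's theorem~\cite[Theorem~4.4.2]{Ho1} gives $v$ with $\bar\partial v=\bar\partial f$ and
\[
\int_{\C^d}|v|^2e^{-2\psi}(1+|z|^2)^{-2}\le\int_{\C^d}|\bar\partial f|^2e^{-2\psi}.
\]
The function $f-v$ is entire. By the growth bound on $V$, it is a polynomial of degree at most $n_1+2$. Hence $P=q(f-v)$ has degree at most $n_1+C/h\le n$.

Let $u\in D$, and let $O$ be the complex ball about $u$ of radius $\varrho=cN^{-2}$. On $O$ we have $\psi\le C$ by Lemma~\ref{green}. The Bochner--Martinelli formula gives
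\[
|v(u)|\le C\varrho^{-d}\|v\|_{L_2(O)}+C\varrho\sup_O|\bar\partial v|.
\]
So $|v(u)|(1+|u|)^{-2}$ is negligible, uniformly on $D$. Since $e-P=qv$, both $|e(0)-P(0)|$ and $\|e-P\|_{L_2(D)}$ are negligible. It remains to use $\int_Dk_nP=P(0)$.
\end{proof}

The next lemma moves a packet into the chart of a smaller cell. Primes refer to the objects attached to $M'$.

\begin{lemma}\label{transfer}
Let $M=M(\xi,m)$ and $M'=M(\xi',m')$ be intersecting cells with $m'=m/R$. Let $b$ be an amplitude for $M'$ supported in $M\cap M'$. Then there is an amplitude $\tilde b$ for $M'$, supported in $\operatorname{supp}b$, such that
\[
\int\tilde b=\int b,\qquad|\tilde b-b|\le CR^2/m,
\]
and $e_M[b]-e_{M'}[\tilde b]$ is uniformly negligible on $\R^d$.
\end{lemma}

\begin{proof}
Since $M'\subset M(\xi',m)$, \eqref{slow} gives $\rho_{\xi,m}\approx\rho_{\xi',m}$. Also $\rho_{\xi',m'}\le\rho_{\xi',m}\le R\rho_{\xi',m'}$. Hence
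\begin{equation}\label{norms}
c|\cdot|_{\xi,m}\le|\cdot|_{\xi',m'}\le CR|\cdot|_{\xi,m}.
\end{equation}
By Lemma~\ref{chart}(a), the matrix $T=\Lambda^{-1}\Lambda'$ has norm at most $C$, and $T^{-1}$ has norm at most $CR$.

For $\zeta\in M$ we have $\rho_{\zeta,m'}(y')\le C\rho_{\xi',m}(y')\le Cm$. So~\eqref{key} for the chart $\Gamma'$ gives
\[
\phi_\zeta(\Gamma'(w))=\zeta\cdot\Lambda'w+O(m|w|^2),\qquad\zeta\in M.
\]
Therefore $\Psi:=G\circ F\circ\Gamma'$ is holomorphic on a fixed ball, and $\Psi(w)=Tw+O(|w|^2)$. The identity $\Gamma\circ\Psi=\Gamma'$ holds near $0$, and hence on that ball. Comparing the last display with~\eqref{key} for $\Gamma$, we obtain
\[
Q(\zeta,w):=\zeta\cdot(\Lambda\Psi(w)-\Lambda'w)=O(m|w|^2),\qquad\zeta\in M.
\]
As $Q$ is linear in $\zeta$, the same bound holds for its $\zeta$-derivatives in the norm $|\cdot|_{\xi,m}$. By~\eqref{norms} it also holds in the norm $|\cdot|_{\xi',m'}$.

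Let $w$ be real with $|w|\le m^{-2/3}$. Both cutoffs equal $1$ at the point $\Gamma'(w)$, and $J(\Psi(w))=J'(w)\det(T^{-1}d\Psi(w))$. Hence
\[
e_M[b](\Gamma'(w))=\frac{J'(w)}{(2\pi)^d}\int b(\zeta)A(\zeta,w)e^{i\zeta\cdot\Lambda'w}\,d\zeta,\qquad A=e^{iQ}\det(T^{-1}d\Psi).
\]
For complex $w$ with $|w|\le m^{-1/2}$, the function $A$ is holomorphic in $w$ and bounded, together with its $\zeta$-derivatives. Write $A=\sum A_\alpha(\zeta)w^\alpha$. Then $A_0=1$ and $A_\alpha=O(m^{|\alpha|/2})$. For $|\alpha|=1$ only the determinant contributes, so $A_\alpha=O(R)$. The $\zeta$-derivatives of $A_\alpha$ obey the same bounds. For $|w|\le m^{-2/3}$, the terms with $|\alpha|\ge r$ add up to $O(m^{-r/6})$, so their contribution is negligible if $r$ is large.

Let $\partial_j$ be the derivative in $\zeta$ along the vector $(\Lambda'^T)^{-1}e_j$, whose norm $|\cdot|_{\xi',m'}$ is $\approx1/m'$. Put
\[
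\tilde b=\sum_{|\alpha|<r}(i\partial)^\alpha(A_\alpha b).
\]
Then $\int\tilde b=\int b$, and $\tilde b-b$ is $O(R/m'+m/m'^2)=O(R^2/m)$ together with its derivatives. Integration by parts shows that $e_M[b]-e_{M'}[\tilde b]$ is negligible on $S=\Gamma'(m^{-2/3}B)$.

Both packets are negligible on $\R^d\setminus S$. For $e_{M'}[\tilde b]$ this follows from~\eqref{decay}, since $m'm^{-2/3}\ge R$. For the other, note that $T^{-1}\Psi(w)=w+O(R|w|^2)$. So $\Psi(m^{-2/3}B)$ contains every real $w$ with $|T^{-1}w|\le m^{-2/3}/2$. For the remaining $w$, the value $\check b(\Lambda w)=\check b(\Lambda'T^{-1}w)$ is negligible by~\eqref{decay} for $M'$.
\end{proof}

\begin{lemma}\label{orth}
Let $m=R^5$. Consider a family of cells of level $m$ with bounded overlap, whose centres satisfy $|H(\xi)-N|<3m$. Choose one amplitude for each cell, and let $E$ be the sum of their packets. Then $\int_D|E|^2\le CR^{2d}mN^{d-1}$.
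\end{lemma}

\begin{proof}
Let $e=e_M[a]$ and $e'=e_{M'}[a']$ be two of the packets, and put $\Theta=\rho_{\xi',m}(y)$, where $y$ belongs to the chart of $M$. We first show that $\int_De\,\overline{e'}$ is negligible if $\Theta\ge Rm$.

Expand $\check a$ and $\check a'$ in~\eqref{pair}. It suffices to estimate, for fixed $\zeta\in M$, $\zeta'\in M'$ and $\beta$, the integral
\begin{equation}\label{osc}
\int e^{i\Phi}\,W(\Gamma(w))\,\chi(m^{1/2}w)\,dt,\qquad\Phi=\zeta\cdot\Lambda w-\phi_{\zeta'}(\Gamma(w)).
\end{equation}
Here $W$ vanishes outside $\Gamma'(\Omega)$, and
\[
W(\Gamma'(w'))=e^{i(\phi_{\zeta'}(\Gamma'(w'))-\zeta'\cdot\Lambda'w')}J'(w')\chi(m^{1/2}w').
\]
By~\eqref{key} and Cauchy's estimates, the derivatives of order $r$ of this function of $w'$ are $O(m^{r/2})$. Near the support of $W\circ\Gamma$ we have $w'=G'(F'(\Gamma(w)))$. Now $\rho_{\zeta'',m}(y)\approx\Theta$ for all $\zeta''\in M'$, and $|\zeta_j'\cdot y|\le\Theta$. So by~\eqref{key} every $t$-derivative of $F'\circ\Gamma$ of positive order is $O(\Theta/m)$. Consequently, the $t$-derivative of order $r$ of the factor multiplying $e^{i\Phi}$ in~\eqref{osc} is $O((\Theta m^{-1/2})^r)$.

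On the other hand,
\[
(\zeta-\zeta')\cdot y=\rho_{\zeta',m}(y)-\rho_{\zeta,m}(y)+H(\zeta)-H(\zeta')\ge\Theta/2-Cm.
\]
By~\eqref{key}, on the support of the integrand $\partial_t\Phi\ge\Theta/4$, and all higher $t$-derivatives of $\Phi$ are $O(\Theta)$. Integrating by parts $r$ times bounds~\eqref{osc} by $Cm^{-r/2}$, which proves the claim.

Now let $\Theta<Rm$ and $\zeta'\in M'$. Since $\rho_{\zeta',m}$ is affine and positive on $Y$, we have $\rho_{\zeta',m}(y\pm v_j)\le2\rho_{\zeta',m}(y)\le3Rm$. Hence $|\Lambda^T(\zeta'-\xi)|\le CRm$. In other words, $M'$ lies in the dilate of $M$ about its centre with ratio $CR$.

Write $M\sim M'$ if each of the two cells lies in this dilate of the other. All other pairs contribute negligibly. If $M\sim M'$, then $|M|\le CR^d|M'|$. By bounded overlap, $\sum_{M'\sim M}|M'|\le CR^d|M|$. Therefore
\[
\int_D|E|^2\le1+C\sum_{M\sim M'}\sqrt{|M||M'|}\le1+CR^{3d/2}\sum_M|M|.
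\]
All the cells lie in the shell $\{|H-N|\le4m\}$, whose volume is at most $CmN^{d-1}$.
\end{proof}

\subsection{Completion of the proof}
We prove~\eqref{goal}. Start with the cell $M(0,RN)=\{H\le RN/4\}$ and the amplitude $a(\zeta)=\chi(8\zeta/(RN))$, which equals $1$ on $nK$. Here $m=RN$, and both $\Lambda$ and $\Lambda^{-1}$ are bounded. The kernel $|\det\Lambda|\check a(\Lambda w)$ has integral $1$ and vanishing higher moments, and it is $O(m^d(1+m|w|)^{-r})$ for every $r$. By~\eqref{sup} and Lemma~\ref{poly}(a), the derivatives of order $r$ of $k_n(\Gamma(w))\chi(m^{1/2}w)$ on $\R^d$ are $O(N^{2d+r})$. Taylor's formula and~\eqref{pair} show that the packet $e$ of $a$ satisfies $\int_Dk_ne=k_n(0)$ up to a negligible error.

By~\eqref{slow}, for each level $m$ the norms $4|\cdot|_{\xi,m}$ form a slowly varying metric on $\R^d$. So there is a partition of unity $\{\chi_\iota\}$ in which $\chi_\iota$ is supported in a set $M(\xi_\iota,m)$, has derivatives $O(1)$ in the norm $|\cdot|_{\xi_\iota,m}$, and the sets $M(\xi_\iota,m)$ have bounded overlap; see~\cite[Lemma~1.4.9 and Theorem~1.4.10]{Ho2}.

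Call a packet on $M(\xi,m)$ \emph{inner} if $H(\xi)\le N-3m$, \emph{outer} if $H(\xi)\ge N+3m$, and an \emph{edge} packet otherwise. The initial packet is an edge packet. As long as the current level $m$ exceeds $R^5$, we refine all edge packets as follows. Split each of their amplitudes $a$ into the pieces $b=\chi_\iota a$, using the partition of level $m'=m/R$. By~\eqref{norms}, each non-zero piece is an amplitude for the cell $M'=M(\xi_\iota,m')$. Replace $e_M[b]$ by $e_{M'}[\tilde b]$ according to Lemma~\ref{transfer}, and add up all the $\tilde b$ with the same $\iota$. Supports do not grow, and the cells of level $m$ have bounded overlap, so this sum is again an amplitude. Inner and outer packets are left unchanged from then on.

There are fewer than $I$ steps, and each involves at most $N^C$ cells. Hence, summing over the final packets,
\begin{equation}\label{sum}
k_n(0)=\sum\int_Dk_ne+O(1).
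\end{equation}

Next we follow the sum of the integrals $\int_{nK}a$ over the current amplitudes. Initially it equals $|nK|$. In one step it changes by $\sum\int_{nK}(\tilde b-b)$. Since $\int\tilde b=\int b$, only the cells $M'$ that meet the boundary of $nK$ contribute. These lie in the shell $\{|H-N|\le m'/2\}$, of volume at most $Cm'N^{d-1}$. By Lemma~\ref{transfer} and bounded overlap, the change is at most $C(R^2/m)m'N^{d-1}=CRN^{d-1}$. Thus, for the final amplitudes,
\begin{equation}\label{volume}
\sum\int_{nK}a=|nK|+O(RN^{d-1}).
\end{equation}

By Lemma~\ref{inout}, every inner or outer packet satisfies $\int_Dk_ne=(2\pi)^{-d}\int_{nK}a$ up to a negligible error. The final edge packets have level $m=R^5$, and they contribute $O(mN^{d-1})$ to~\eqref{volume}. Let $E$ be their sum, and put $n'=\lfloor(N-6m)/h\rfloor$. By Lemma~\ref{inout}(a), $\int_Dk_{n'}E$ is negligible. By Theorem~\ref{degree},
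\[
\int_D(k_n-k_{n'})^2=k_n(0)-k_{n'}(0)\le C\,\frac{n-n'}{n'}\,k_n(0)\le CmN^{d-1}.
\]
The Cauchy--Schwarz inequality and Lemma~\ref{orth} now give $|\int_Dk_nE|\le CR^dmN^{d-1}$. Together with~\eqref{sum} and~\eqref{volume}, this proves~\eqref{goal}, and with it Theorem~\ref{asymp}. \qed

\section{Sharpness}\label{sharpness}

\begin{proof}[Proof of Theorem~\ref{sharp}]
(a) Replacing a polynomial by its even part does not change its value at the origin and does not increase its norm. So $\lambda_{2j+1}(D,0)=\lambda_{2j}(D,0)$. Put $a_n=(2\pi)^{-d}n^d|K|\lambda_n(D,0)$. Then $a_n\to1$ by Theorem~\ref{asymp}, and
\[
a_{2j+1}-a_{2j}=a_{2j}\Bigl(\Bigl(1+\frac1{2j}\Bigr)^d-1\Bigr)=(1+o(1))\frac d{2j}.
\]
Hence, for large $j$, we have $|a_n-1|\ge d/(3n)$ for $n=2j$ or for $n=2j+1$.

(b) Let $D=\{u:u_i\ge0,\ \sum u_i\le1\}$ and $x=0$. Under the normalized Lebesgue measure on $D$, the variable $t=\sum u_i$ has density $d\,t^{d-1}$ on $[0,1]$. The orthonormal Jacobi polynomials $\pi_j$ for this density satisfy
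\[
\sum_{j=0}^n\pi_j(0)^2=\sum_{j=0}^n\frac{2j+d}d\binom{j+d-1}j^2=\binom{n+d}d^2.
\]
Using polynomials in $t$, we get $\lambda_n(D,0)\le|D|\binom{n+d}d^{-2}$. Theorem~\ref{degree}, iterated from $\lambda_0(D,0)=|D|$, gives the opposite inequality. So equality holds at every step.
\end{proof}

\end{document}
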